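# Exceptional conjugates in the logarithmic equidistribution of torsion points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dimitrov and Habegger conjectured that the average of $\log|P|$ over the Galois orbit of a generic torsion point tends to the Mahler measure of $P$, with a power saving. After a standard reduction, we prove this for every $P$ up to a bounded number of exceptional conjugates. Exceptional conjugates repel one another, much as Siegel zeros do: two unrelated polynomials cannot both have one at the same order. This proves Ih's conjecture for divisors with two unrelated nondegenerate components. We also show that counterexamples to Ih's conjecture for units at prime orders would force superpolynomial cyclotomic class numbers. Finally, we prove the asymptotic arithmetic Bézout theorem of Gualdi and Sombra with a power saving, for all square systems and all small translates.

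## 1. Introduction

A *polynomial* is a Laurent polynomial with coefficients in $\overline{\mathbb Q}\subset\mathbb C$. Let $\mathbb G^d=(\mathbb C^\times)^d$, and let $\mathbb S^d$ be the compact torus with its probability Haar measure. Write $V_P\subset\mathbb G^d$ for the zero set of $P$, and $m(P)=\int_{\mathbb S^d}\log|P|$. For an algebraic point $\alpha\in\mathbb G^d$ put
$$\delta(\alpha)=\inf\{|m|: m\in\mathbb Z^d\setminus\{0\},\ \alpha^m=1\},\qquad \varepsilon(\alpha)=\frac1{\delta(\alpha)}+\sum_i h(\alpha_i).$$
Here $|\cdot|$ is the maximum norm and $h$ is the Weil height.

Gualdi and Sombra [GS1] computed the limit height of the intersection of a line with its torsion translates. They identified equidistribution against logarithmic singularities as the obstacle to a general theorem. For intersections these singularities have codimension two, and the general limit formula has since been proved [GS2, DHS]. The basic open problem concerns singularities along a divisor.

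**Conjecture** [DH, Conjecture 1.3]. *For every $P\ne0$ there is $\kappa>0$ such that torsion points $\zeta$ of order $N$, with $\delta(\zeta)$ large, satisfy*
$$\frac1{\varphi(N)}\sum_{\sigma\in(\mathbb Z/N)^\times}\log|P(\zeta^\sigma)|=m(P)+O(\delta(\zeta)^{-\kappa}).\tag{1}$$

Its main application would be Ih's conjecture: the torsion points at which $P$ is an $S$-unit are not Zariski dense, unless $V_P$ is a union of torsion cosets.

### Previous results

- Formula (1) is known for $d=1$ [BIR]. It is also known for *essentially atoral* $P$, meaning that, apart from torsion cosets, the Zariski closure of $V_P\cap\mathbb S^d$ has codimension at least two [DH]. The resulting cases of Ih's conjecture in higher dimension carry the same hypothesis.
- Averages over finite subgroups converge for atoral $P$ [LSV, DH]. For arbitrary integer $P$, Dimitrov [Di] proved convergence over the full groups $\mu_N^d$. He used a sub-Liouville bound valid outside a bounded exceptional set.
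- Habegger [Ha] showed that very close rational approximations to an analytic set are rare away from its algebraic part. Cheng [Ch] proved that only polylogarithmically many conjugates of a symmetric five-term sum of roots of unity are very small. Assuming uniform $abc$, he bounded all conjugates at prime orders.
- The limit formula of [DHS] has no error term. Lin [Li] obtained one for torsion translates of the line in [GS1].

### New results

Call $P$ *nondegenerate* if it is irreducible and its Newton polytope has dimension $d$. For irreducible $P$, this means that $V_P$ has finite stabilizer.

Up to a constant and a monomial, every nonzero polynomial is a product of terms $P_i\circ\pi_i$, with $P_i$ nondegenerate and $\pi_i:\mathbb G^d\to\mathbb G^{d_i}$ a surjective homomorphism. Since $\delta(\pi_i\zeta)\gg\delta(\zeta)$, it suffices to study (1) for nondegenerate $P$.

Call a torsion point $\zeta\in\mathbb G^d$ of order $N$ *exceptional for $P$* if
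$$|P(\zeta)|<\exp(-N^{1-1/(3d)}).$$

**Theorem A.** *Let $P$ be nondegenerate. There are $C,\kappa>0$ such that the following hold for torsion points with $\delta(\zeta)\ge C$.*

1. *At most $C$ points of any given order are exceptional. For each $\gamma>0$, only $O_\gamma(Y^\gamma)$ points of order at most $Y$ are exceptional.*
2. *For every $\zeta$, of order $N$,*
$$\frac1{\varphi(N)}\sum_{\zeta^\sigma\text{ not exceptional}}\log|P(\zeta^\sigma)|=m(P)+O(\delta(\zeta)^{-\kappa}).$$

Call nondegenerate $P,Q$ in $d$ variables *commensurable* if $\psi_1(V_P)=\psi_2(V_Q)$ for some isogenies $\psi_1,\psi_2$ of $\mathbb G^d$.

**Theorem B (repulsion).** *Let $P,Q$ be nondegenerate in $d$ variables. There are $C>0$ and finitely many pairs of isogenies with $\psi_1(V_P)=\psi_2(V_Q)$ having the following property. If $\zeta,\xi\in\mu_N^d$ satisfy $\delta(\zeta),\delta(\xi)\ge C$ and*
$$\max(|P(\zeta)|,|Q(\xi)|)<\exp(-CN^{1-1/(2d)}),$$
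*then $\psi_1(\zeta)=\psi_2(\xi)$ for one of these pairs.*

So if $P$ and $Q$ are incommensurable, then for each $N$ at least one of them satisfies (1) at all points of order $N$ with $\delta$ large.

**Corollary 1 (Ih's conjecture for two components).** *Let $P,Q$ be nondegenerate in $d\ge2$ variables, with no Galois conjugate of $Q$ commensurable with $P$. Let $S$ be a finite set of primes. The torsion points at which $PQ$ is an $S$-unit lie in finitely many proper algebraic subgroups.*

For example, let $P_k=x+x^{-1}+y+y^{-1}-k$. The curves $P_1=0$ and $P_3=0$ have trivial stabilizers, so isogenies map them birationally onto their images. They have genus one and distinct $j$-invariants, $-1/15$ and $47^3/63$. Hence the corollary applies to $P_1P_3$, although both factors vanish along real curves in $\mathbb S^2$.

For a finite subgroup $G\subset\mathbb G^d$, let $\delta(G)$ be the least $|m|>0$ with $x^m=1$ on $G$.

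**Corollary 2.** *Let $P$ be a product of nondegenerate polynomials. For every finite subgroup $G$, of exponent $N$,*
$$\frac1{|G|}\sum_{\zeta\in G,\ P(\zeta)\ne0}\log|P(\zeta)|=m(P)+O\Big(\delta(G)^{-\kappa}+\frac N{|G|}\Big).$$

For such $P$, the periodic-point problem of [LSV] thus remains open only for groups with a cyclic subgroup of bounded index.

Let $h_p^+$ be the class number of $\mathbb Q(\cos(2\pi/p))$.

**Theorem C.** *Let $P$ have integer coefficients and $m(P)>0$, and let $A>0$. Suppose that $\zeta$ has prime order $p$, that $\delta(\zeta)\ge C(P,A)$, and that $P(\zeta)$ is a unit. Then $P(\zeta)$ is not a cyclotomic unit, and $h_p^+>p^A$.*

In particular, any polynomial bound on $h_p^+$ implies Ih's conjecture for units at prime orders, for all integer polynomials.

A finite family $\mathbf f=(f_i)$ of polynomials is *coprime* if it has no common irreducible factor. Put $|\mathbf f|=\max_i|f_i|$ and $\lambda_{\mathbf f}=\log^+(1/|\mathbf f|)$. We write $\lambda_P$ for a single polynomial.

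**Theorem D.** *The following hold for all algebraic $\alpha$ with $\varepsilon(\alpha)$ small enough.*

1. *Let $\mathbf f$ be coprime. Let $\Phi$ be compactly supported on $\mathbb G^d$ and $C^1$ where $\mathbf f\ne0$, with $|\Phi|\ll1+\lambda_{\mathbf f}$ and $|\nabla\Phi|\ll e^{C\lambda_{\mathbf f}}$. Then the average of $\Phi$ over the conjugates of $\alpha$ is $\int_{\mathbb S^d}\Phi+O(\varepsilon(\alpha)^\kappa)$.*
2. *Let $g_1,\dots,g_n$ be nonzero polynomials in $n\ge2$ variables, and let $\alpha=(\alpha_2,\dots,\alpha_n)\in(\mathbb G^n)^{n-1}$. The system $g_1(x)=g_2(\alpha_2x)=\dots=g_n(\alpha_nx)=0$ has finitely many solutions in $\mathbb G^n$. Counted with multiplicity,*
$$\sum_x h(1:x_1:\dots:x_n)=\mathcal H+O(\varepsilon(\alpha)^\kappa),$$
*where $\mathcal H$ is the limit determined in [DHS].*

Part 1 answers the question on small points in [DH, §1.1], for test functions of the stated regularity. Part 2 answers together the two questions following the main theorem of [GS1], on rates and on small points, for arbitrary systems.

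We do **not** prove that exceptional points are absent. The full conjecture (1) remains open, as does Ih's conjecture for a general irreducible divisor.

Restricting to one-parameter subgroups and applying [BMZ] is a strategy taken from [DH], which builds on work of Duke and Habegger. The phenomenon of a bounded exceptional set is due to Dimitrov [Di].

## 2. Quoted results

Positive constants $C,c,\kappa$ and implied constants depend only on the fixed data, and may change from line to line. For a number field $K\subset\mathbb C$, write $\mathbb E_K$ for the average over conjugates over $K$, and put $\mathbb E=\mathbb E_{\mathbb Q}$. Write $\mathbf e(x)=\exp(2\pi ix)$, coordinatewise, and $y^+=\max(y,0)$.

**(T1)** [FRL] If $\beta\ne0$ has degree $n$ over $K$, then $|\mathbb E_K(\beta/|\beta|)|\ll_K(h(\beta)+n^{-1}\log 2n)^{1/3}$.

**(T2)** [Na] If $F(t)$ has at most $k$ terms and $J\subset\mathbb S^1$ has measure $|J|>0$, then every coefficient of $F$ is $\ll_k|J|^{1-k}\sup_J|F|$.

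By induction on $d$, (T2) gives $\int_{\mathbb S^d}(\lambda_P-T)^+\ll e^{-\kappa T}$ for any $P\neq0$ and $T\ge0$.

**(T3)** [BMZ, Theorem 1.7] Let $Z\subset\mathbb G^n$ be closed, defined over $\overline{\mathbb Q}$, and of pure codimension two. The points of $Z$ that lie in one-dimensional algebraic subgroups are contained in finitely many proper algebraic subgroups.

**(T4)** [Ha, Theorem 2] Let $X\subset\mathbb R^d$ be closed and definable in $\mathbb R_{\rm an}$. Let $X^{\rm alg}$ be the union of its connected positive-dimensional semialgebraic subsets. Given $\gamma>0$, there are $C,\vartheta>0$ with the following property. For all $s\ge1/\vartheta$ and $Y\ge1$, at most $CY^\gamma$ rational points of multiplicative height at most $Y$ have distance $<Y^{-s}$ from $X$ and distance $\ge Y^{-\vartheta s}$ from $X^{\rm alg}$.

**(T5)** [Ax] The Zariski closure of the image under $\mathbf e$ of a nonconstant analytic semialgebraic arc is a coset of a positive-dimensional subtorus.

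We also use Liouville's inequality. If $P$ is defined over $K$ and $\zeta$ is torsion of order $N$, then $h(P(\zeta))\ll1$. Hence, when $P(\zeta)\ne0$,
$$\mathbb E_K\big|\log|P(\zeta)|\big|\ll1,\qquad\lambda_P(\zeta)\ll N.\tag{2}$$

## 3. Averages in codimension two

In this section $\varepsilon=\varepsilon(\alpha)$ is sufficiently small.

**Lemma 3.1.** *Fix $0<b\le1$. If $\Phi:\mathbb C^d\to\mathbb R$ satisfies $|\Phi|\le L$ and $|\Phi(x)-\Phi(y)|\le L|x-y|^b$, then $\mathbb E_K\Phi(\alpha)=\int_{\mathbb S^d}\Phi+O(L\varepsilon^\kappa)$.*

*Proof.* We have $\mathbb E_K|\log|\alpha_i||\ll\varepsilon$. So projecting the conjugates radially to $\mathbb S^d$ costs $O(L\varepsilon^b)$.

Let $0<|m|\le\varepsilon^{-1/2}$ and $\beta=\alpha^m$. Then $h(\beta)\le\varepsilon^{1/2}$. If $\beta$ is a root of unity, its order is at least $\delta(\alpha)/|m|\ge\varepsilon^{-1/2}$. Otherwise Dobrowolski's theorem gives $h(\beta)\gg(\deg\beta)^{-2}$. In both cases $\deg\beta\gg\varepsilon^{-1/4}$, so (T1) gives $\mathbb E_K(\beta/|\beta|)\ll\varepsilon^{1/15}$.

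Replace $\Phi|_{\mathbb S^d}$ by its Fejér mean of order $J$. The total error is $\ll L(\varepsilon^b+J^{-b/2}+J^d\varepsilon^{1/15})$. Take $J$ to be a small power of $1/\varepsilon$. ∎

In particular, a fixed nonzero polynomial does not vanish at $\alpha$. Cutting off outside a compact neighbourhood of $\mathbb S^d$ also gives, for $T\ge0$,
$$\mathbb E_K\max(\log|P(\alpha)|,-T)=m(P)+O(e^T\varepsilon^\kappa+e^{-\kappa T}).\tag{3}$$
The conjugates outside that neighbourhood contribute only $O((1+T)\varepsilon)$.

After scaling and enlarging $K$, the coefficients of any coprime family lie in $\mathcal O_K$ and generate the unit ideal. Call such a family *normalized*. For a place $v$ of $K(\alpha)$, let $n_v$ be the local degree divided by the global degree, and put
$$\lambda_v=\log^+\frac1{\max_i|f_i(\alpha)|_v},\qquad\|\alpha\|_v=\max_i\max(|\alpha_i|_v,|\alpha_i|_v^{-1}).$$

**Proposition 3.2.** *For a normalized coprime family and all $T\ge0$,*
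$$\sum_{v\nmid\infty}n_v\lambda_v+\sum_{v\mid\infty}n_v(\lambda_v-T)^+\ll e^{-\kappa T}+\varepsilon^\kappa.$$

*Proof.* Let $I$ be the intersection of $\mathbb Z[X]$ with the ideal generated by $\mathbf f$ in $\mathcal O_K[X^{\pm1}]$. The latter ideal lies in no prime of height one. By lying-over, neither does $I$.

Suslin's monic polynomial theorem [La, III.3] says that an ideal of $R[X]$ of height greater than $\dim R$ contains a monic polynomial after a change of variables. So we can write $\mathbb Z[X]=\mathbb Z[s_1,\dots,s_d]$ and find $f\in I$ monic of degree $k\ge1$ in $s_1$. Its resultant with an element of $I$ coprime to $f$ is a nonzero $g\in I\cap\mathbb Z[s_2,\dots,s_d]$. Write $g=ag_0$, with $a\in\mathbb Z$ and $g_0$ primitive.

*An auxiliary polynomial.* Let $1\le t\le E$ be integers. Consider the $2^{E^d}$ polynomials $F\in\mathbb Z[X]$ with coefficients $0,1$ and partial degrees below $E$. Division by $f-W$, with $W$ a new variable, gives an expansion
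$$F=\sum_{i<k}\sum_{j\ge0}F_{ij}\,s_1^if^j.$$
Here each $F_{ij}\in\mathbb Z[s_2,\dots,s_d]$ has degree $O(E)$ and coefficients of size $e^{O(E)}$.

Each $F_{ij}$ has $e^{O(tE^{d-1})}$ possible residues modulo $a^t$. The same bound holds modulo $g_0^t$ over $\mathbb Q$. Indeed, if $g_0$ is nonconstant, make it monic in one variable by a linear change and scaling over $\mathbb Q$, and expand in its powers. The residue is determined by $O(tE^{d-2})$ rational numbers with numerators and denominators $e^{O(E)}$.

Taken together, these residues for $j<t$ have $e^{O(t^2E^{d-1})}$ possible values. Put $E=C_1t^2$, with $C_1$ a large integer. Two of our polynomials then have the same residues. By Gauss's lemma, their difference is
$$F=Af^t+Bg^t\ne0,$$
with coefficients in $\{0,\pm1\}$ and with $A,B\in\mathbb Z[X]$ of degree $O(E)$.

*Nonvanishing.* The function $\min(1,|F(x)|)(1-E\operatorname{dist}(x,\mathbb S^d))^+$ is $O(E^{d+1})$-Lipschitz. Its integral over $\mathbb S^d$ is at least $E^{-2d}\int|F|^2\ge E^{-2d}$. By Lemma 3.1, $F(\alpha)\ne0$ provided $E\le\varepsilon^{-c}$.

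*Local bounds.* At a finite place, $f,g\in I$ gives
$$\log|F(\alpha)|_v\le-t\lambda_v+CE\log\|\alpha\|_v.$$
For infinite places, let $Z=\{f=g=0\}\subset\mathbb C^d$. Since $F$ vanishes to order at least $t$ on $Z$, Taylor's formula gives
$$|F(x)|\le(eE)^d\|x\|^{dE}\min(1,dE\operatorname{dist}(x,Z))^t.$$
The Łojasiewicz inequality gives $\min(1,\operatorname{dist}(x,Z))\ll\|x\|^C\max(|f(x)|,|g(x)|)^c$. Therefore
$$\log|F(\alpha)|_v\le-ct(\lambda_v-C\log E)^++C\log E+CE\log\|\alpha\|_v.$$

The product formula now yields
$$\sum_{v\nmid\infty}n_v\lambda_v+\sum_{v\mid\infty}n_v(\lambda_v-C\log E)^+\ll\frac{\log E+E\varepsilon}{t}\ll E^{-1/3}.$$
Choose $t$ maximal with $E\le\min(e^{T/C},\varepsilon^{-c})$. If there is no such $t$, then $T$ is bounded and $t=1$ suffices. ∎

Splitting the conjugates over $\mathbb Q$ into orbits over $K$, we obtain for every coprime family
$$\mathbb E(\lambda_{\mathbf f}(\alpha)-T)^+\ll e^{-\kappa T}+\varepsilon^\kappa.\tag{4}$$

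**Proof of Theorem D.** For part 1, let $T\ge1$ and $\chi=\min(1,(T+1-\lambda_{\mathbf f})^+)$. Lemma 3.1 applies to $\Phi\chi$ with $L=e^{O(T)}$. Also $|\Phi|(1-\chi)\ll(\lambda_{\mathbf f}-T/2)^+$, whose average and integral are bounded by (4) and (T2). Take $T=c\log(1/\varepsilon)$ with $c$ small.

For part 2, the variety of pairs $(\alpha,x)$ solving the system has dimension at most $n(n-1)$. So it is finite and flat over a dense open set of parameters, which contains our $\alpha$. On this set the Chow form $\prod_x(u_0+u_1x_1+\dots+u_nx_n)$ is proportional to a form whose coefficients are a fixed normalized coprime family $\mathbf f(\alpha)$.

For a product of complex linear forms put $\Psi(\prod L_j)=\prod|L_j|\big/|\prod L_j|$, using maximum norms of coefficients. Gauss's lemma gives
$$\sum_xh(1:x)=\sum_vn_v\log|\mathbf f(\alpha)|_v+\sum_{v\mid\infty}n_v\log\Psi(\mathbf f(\alpha)_v).$$
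The finite places contribute $O(\varepsilon^\kappa)$ by Proposition 3.2.

The function $\Psi$ is positive, continuous and semialgebraic on a projective variety. Hence $\log\Psi$ is bounded and Hölder continuous. The argument for part 1 therefore applies, near $\mathbb S^d$ and at each infinite place of $K$, to $\log|\mathbf f|+\log\Psi(\mathbf f)$. Conjugates away from $\mathbb S^d$ contribute $O(T\varepsilon+e^{-\kappa T}+\varepsilon^\kappa)$. So the height is a constant plus $O(\varepsilon^\kappa)$, and [DHS] identifies the constant. ∎

## 4. Repulsion

We now need a pointwise bound that saves a power of the order, even when $\delta(\zeta)$ is much smaller than the order.

**Lemma 4.1.** *Let $\zeta\in\mathbb G^n$ have order $N$. There is a primitive $a\in\mathbb Z^n$ such that the order $q$ of $\zeta$ modulo $H_a=\{t^a:t\in\mathbb C^\times\}$ satisfies $q|a|\le N^{1-1/n}$. Moreover $\zeta=\eta\,\omega^a$, with $\eta$ of order $q$ and $\omega\in\mu_N$.*

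*Proof.* The lattice $\mathbf e^{-1}(\langle\zeta\rangle)\subset\mathbb R^n$ has covolume $1/N$. By Minkowski's theorem it has a primitive vector $w$ with $|w|\le N^{-1/n}$. Let $M$ be the order of $\mathbf e(w)$, and put $a=Mw$. Then $a$ is primitive and $\langle\zeta\rangle\cap H_a=\langle\mathbf e(w)\rangle$. So $q=N/M$ and $q|a|=N|w|$. The last assertion holds because $H_a$ is a direct factor of $\mathbb G^n$. ∎

**Proposition 4.2.** *Let $\mathbf f$ be a coprime family in $n$ variables. If $\zeta$ has order $N$ and $\delta(\zeta)\ge C$, then $\lambda_{\mathbf f}(\zeta)\le CN^{1-1/n}$.*

*Proof.* For $n=1$ the family has no common zero, so the claim is clear. Let $n\ge2$. Taking linear combinations, we may assume that $\mathbf f=(f,g)$, with $f,g$ nonzero and defined over $\mathcal O_K$.

Put $D=N^{1-1/n}\ge\sqrt N$ and $U=\lambda_{\mathbf f}(\zeta)$. Suppose that $U/D$ exceeds a large constant. With the notation of Lemma 4.1, let
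$$F(t)=f(\eta t^a),\qquad G(t)=g(\eta t^a),$$
multiplied by powers of $t$ to become ordinary polynomials of degree at most $R$, where $1\le R\ll|a|$. They have at most $k=O(1)$ terms. Their coefficients are integers of $L=K(\eta)$ with bounded conjugates.

Since $\delta(\zeta)$ is large, $F(\omega)\ne0$. So $F$ has a nonzero coefficient, and that coefficient has modulus at least $e^{-Cq}$.

We claim that $F$ has a root $\beta$ within $r=e^{-U/(2k)}$ of $\omega$. Otherwise, factoring $F$ shows that $|F|\le e|F(\omega)|$ on the arc $|t-\omega|\le r/R$. Then (T2) gives $e^{-Cq}\ll(R/r)^ke^{-U}$. This is impossible, because $q+\log R\ll D$.

As $\beta$ is a root of $F$, we have $[L(\beta):L]\le R$ and $[L(\beta):L]\,h(\beta)\ll1$. Thus
$$[L(\beta):\mathbb Q]\ll D,\qquad[L(\beta):\mathbb Q]\,R\,h(\beta)\ll D.\tag{5}$$
If $\beta$ were a root of unity, its order would be $O(D^2)$. Since $\beta\ne\omega$, this would give $|\beta-\omega|\gg(ND^2)^{-1}$, contradicting the choice of $r$. So $\beta$ has infinite order.

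Next, $|G(\beta)|\le|G(\omega)|+O(Rr)\le e^{-U/(3k)}$. By (5) and Liouville's inequality, a nonzero $G(\beta)$ would have modulus at least $e^{-CD}$. Hence $G(\beta)=0$.

The point $\eta\beta^a$ now lies both on $\{f=g=0\}$ and in the one-dimensional group $\langle\eta\rangle H_a$. By (T3), $\eta^m\beta^{a\cdot m}=1$ for some $m$ in a fixed finite subset of $\mathbb Z^n\setminus\{0\}$. Since $\beta$ has infinite order, $a\cdot m=0$ and $\eta^m=1$. So $\zeta^m=1$, contradicting the size of $\delta(\zeta)$. ∎

**Proof of Theorem B.** We prove the assertion for points $(\zeta,\xi)$ in a fixed torsion coset $\Sigma=\theta H\subset\mathbb G^d\times\mathbb G^d$, by induction on $\dim H$. Here $H$ is connected and $\theta$ is torsion. The theorem is the case $\Sigma=\mathbb G^{2d}$. Let $\pi_1,\pi_2$ be the projections.

If some $\pi_i|_H$ is not surjective, then $\delta(\zeta)$ or $\delta(\xi)$ is bounded, and there is nothing to prove. Assume both are surjective. Then $P\circ\pi_1$ and $Q\circ\pi_2$ are nonzero on $\Sigma$.

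Suppose they are coprime on $\Sigma$. Apply Proposition 4.2 to $\theta^{-1}(\zeta,\xi)\in H\cong\mathbb G^n$, where $n\le2d$. This point has order $O(N)$. For large $C$ the hypothesis of Theorem B violates the bound in the proposition, so the point satisfies a bounded multiplicative relation in $H$. Thus $(\zeta,\xi)$ lies in one of finitely many smaller torsion cosets, and induction applies.

Otherwise the two divisors on $\Sigma$ share a component $Z$. Let $K_i$ be the identity component of $\ker(\pi_i|_H)$. The map $\pi_i|_\Sigma$ is the quotient by $K_i$ followed by a finite étale map. Hence $Z$ is stable under $K_1$ and $K_2$, and $\pi_1(Z)=V_P$, $\pi_2(Z)=V_Q$.

It follows that the connected group $\pi_1(K_2)$ stabilizes $V_P$, so it is trivial. Thus $K_2$ is trivial, and by symmetry so is $K_1$. Both $\pi_i|_H$ are therefore isogenies, and we can choose isogenies with $\psi_1\pi_1=\psi_2\pi_2$ on $H$. After multiplying both by the order of $\theta$, this identity holds on $\Sigma$. It gives $\psi_1(V_P)=\psi_2(V_Q)$ and $\psi_1(\zeta)=\psi_2(\xi)$. ∎

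## 5. Proof of Theorem A

For $a\in\mathbb Z^d\setminus\{0\}$ write
$$P(xt^a)=\sum_jP_{a,j}(x)\,t^j,$$
and let $\mathbf P_a$ be the family of nonzero $P_{a,j}$. This family is coprime. Indeed, a common irreducible factor would be $P$ itself, whereas the Newton polytope of each $P_{a,j}$ lies in a hyperplane.

Only finitely many families $\mathbf P_a$ occur, since each comes from a partition of the terms of $P$. Let $\lambda_*$ be the sum of the corresponding functions $\lambda_{\mathbf P_a}$. For $\delta=\delta(\zeta)$ large, (4) and Proposition 4.2 give
$$\mathbb E(\lambda_*(\zeta)-T)^+\ll e^{-\kappa T}+\delta^{-\kappa},\qquad\lambda_*(\zeta)\ll N^{1-1/d}.\tag{6}$$

**Lemma 5.1.** *For each $\gamma>0$ there is $A\ge1$ such that, for $Y\ge2$, only $O(Y^\gamma)$ torsion points of order at most $Y$ satisfy*
$$A(\log Y+\lambda_*(\zeta))<\lambda_P(\zeta)<\infty.\tag{7}$$

*Proof.* Let $X=\{x\in[0,1]^d:P(\mathbf e(x))=0\}$. If a coset $zH_a$ lies in $V_P$, then $\mathbf P_a(z)=0$. So by (T5) and continuity, every point of $\mathbf e(X^{\rm alg})$ is a common zero of some family $\mathbf P_a$.

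Write $\zeta=\mathbf e(x)$ with $x\in[0,1)^d$. The preceding observation and the Łojasiewicz inequality give
$$\operatorname{dist}(x,X^{\rm alg})\gg e^{-\lambda_*(\zeta)},\qquad\min(1,\operatorname{dist}(x,X))\ll e^{-c\lambda_P(\zeta)}.$$

Assume (7), and choose a power $s$ of $2$ with $Y^{-2s}\le e^{-c\lambda_P(\zeta)/2}<Y^{-s}$. Take $\vartheta$ from (T4) for the exponent $\gamma/2$. If $A$ is large, then
$$s\ge1/\vartheta,\qquad\operatorname{dist}(x,X)<Y^{-s},\qquad\operatorname{dist}(x,X^{\rm alg})\ge Y^{-\vartheta s}.$$
By (2), only $O(\log Y)$ values of $s$ occur. Apply (T4) to each. ∎

**Part 1.** Apply Theorem B with $Q=P$, noting that $N\ge\delta$ is large. One exceptional point of order $N$ then determines every other one up to boundedly many choices.

For large $Y$, every exceptional point with order in $(Y/2,Y]$ satisfies (7), by (6). Lemma 5.1 and dyadic summation give the second assertion.

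**Part 2.** Fix $\zeta$, and take $a,q$ from Lemma 4.1. Put $\rho=\log^+(|\mathbf P_a|/|P|)$, so that $\lambda_P\le\rho+\lambda_*$.

The conjugates of $\zeta$ lie on $\varphi(q)$ circles $\{\zeta^{\sigma_0}t^a:|t|=1\}$. On one such circle, the powers $\zeta^\sigma$ with $\sigma\equiv\sigma_0\pmod q$ are $N/q$ equally spaced points. If $r\mid N$ is squarefree and prime to $q$, those with $r\mid\sigma$ are $N/(qr)$ equally spaced points. By inclusion–exclusion, an arc of measure $y$ contains
$$y\,\varphi(N)/\varphi(q)+O(\tau(N))$$
conjugates, where $\tau$ is the divisor function.

On each circle $|\mathbf P_a|$ is constant, and it equals the largest coefficient modulus of $P(\zeta^{\sigma_0}t^a)$. Hence the set where $\rho>s$ consists of $O(|a|)$ arcs. By (T2), their total measure is $O(e^{-s/k})$, where $k$ is the number of terms of $P$. The proportion of conjugates with $\rho>s$ is therefore
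$$\ll e^{-s/k}+\frac{q|a|\tau(N)}{\varphi(N)}\ll e^{-s/k}+N^{-1/(2d)}.\tag{8}$$

Apply Lemma 5.1 with $Y=N$ and $\gamma=1/(24d)$. The non-exceptional conjugates satisfying (7) contribute
$$\ll N^{\gamma}N^{1-1/(3d)}/\varphi(N)\ll N^{-1/(4d)}$$
to the average of $\lambda_P$. At conjugates not satisfying (7),
$$(\lambda_P-T)^+\le\big(\min(\rho,A\log N)-T/2\big)^++(A\lambda_*-T/2)^+.$$
Bound the first term by integrating (8), and the second by (6). Since $\delta\le N$, we obtain
$$\frac1{\varphi(N)}\sum_{\zeta^\sigma\text{ not exceptional}}(\lambda_P(\zeta^\sigma)-T)^+\ll e^{-\kappa T}+\delta^{-\kappa}.\tag{9}$$

Finally, $\log|P|=\max(\log|P|,-T)-(\lambda_P-T)^+$. By part 1, removing the exceptional terms from (3) costs $O(T/\varphi(N))$. Combine (3) and (9), with $T=c\log\delta$ and $c$ small. ∎

## 6. The corollaries

**Proof of Corollary 1.** Let $K$ be a Galois number field containing all the coefficients. Enlarge $S$ so that the nonzero coefficients are $S$-units. Suppose there is a sequence of torsion points with $\delta(\zeta)\to\infty$ at which $PQ$ is an $S$-unit. Then both $P(\zeta)$ and $Q(\zeta)$ are $S$-units.

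Suppose that, along a subsequence, no conjugate of $\zeta$ is exceptional for any conjugate of $P$. For each place $v$ of $K$, consider the average of $\log|P|_v$ over the conjugates of $\zeta$ over $K$.

- At infinite places it tends to the local Mahler measure, by (3) and (9).
- At finite places it tends to the logarithm of the Gauss norm of $P$. This follows from non-archimedean equidistribution [CL] and the theorem of Tate and Voloch [TV], which bounds the nonzero values $|P(\zeta)|_v$ away from zero.
- At finite places outside $S$, both the average and its limit vanish.

By the product formula, the weighted sum of these limits is zero. But this sum equals $m(R)/[K:\mathbb Q]$, where $R$ is the primitive integer polynomial proportional to the norm of $P$. An integer polynomial of Mahler measure zero factors over $\overline{\mathbb Q}$ into binomials and a monomial [Bo]. This is impossible, because $P$ is nondegenerate and $d\ge2$.

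So eventually some conjugate of $\zeta$ is exceptional for a conjugate of $P$. The same holds for $Q$. These two points have the same order, so Theorem B makes a conjugate of $P$ commensurable with a conjugate of $Q$. This contradicts the hypothesis. Hence $\delta(\zeta)$ is bounded. ∎

**Proof of Corollary 2.** A character $x^m$ with $m\ne0$ has order at least $\delta(G)/|m|$ on $G$. So the proportion of points of $G$ with $\delta(\zeta)<Y$ is $O(Y^{d+1}/\delta(G))$. Take $Y=\delta(G)^{1/(d+2)}$, which we may assume is large by (2).

Among the remaining Galois orbits, those containing an exceptional point for some factor of $P$ have total size $\ll\sum_{n\mid N}\varphi(n)=N$, by Theorem A(1). Bound the contributions of these two kinds of orbit by (2). Apply Theorem A(2) on all other orbits. ∎

## 7. Cyclotomic units

Consider real functions $\ell$ on $\mathbb F_p^\times$, along a sequence of primes $p\to\infty$. Call the sequence *spiked* if:

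- $\sum|\ell|\ll p$;
- $\max|\ell|\gg p$;
- $\ell=o(p)$ uniformly outside a set $\mathcal E$ of bounded size.

The *logarithmic vector* of a unit $w\in\mathbb Q(\mu_p)$ is $\sigma\mapsto\log|w^\sigma|$.

**Proposition 7.1.** *The logarithmic vectors of cyclotomic units cannot form a spiked sequence.*

We first record a standard mean value estimate. Put $M_\chi(z)=\sum_{n\le z}\mu(n)\chi(n)/n$. For fixed $z\ge1$, summing over the nontrivial characters modulo $p$,
$$\frac1p\sum_\chi|L(1,\chi)|^2\ll1,\qquad\frac1p\sum_\chi\Big|\frac1{L(1,\chi)}-M_\chi(z)\Big|^2\ll\frac1z+o(1).\tag{10}$$

To see this, use Pólya–Vinogradov to truncate $L(1,\chi)$ at $p^{3/4}$, with error $O(p^{-1/4}\log p)$. Orthogonality gives the first bound. The product of this truncation with $M_\chi(p^{1/8})$ is
$$1+\sum_{p^{1/8}<n\le p^{7/8}}a_n\chi(n)/n,\qquad|a_n|\le\tau(n).$$
So $1-L(1,\chi)M_\chi(p^{1/8})$ has mean square $O(p^{-1/16})$. Divide by $L(1,\chi)$, using Siegel's bound $|L(1,\chi)|\gg p^{-1/100}$. Finally, $M_\chi(p^{1/8})-M_\chi(z)$ has mean square $O(1/z)$.

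**Proof of Proposition 7.1.** The idea is that a spike would force the exponents of the unit to vary smoothly, which integers cannot do.

Up to a root of unity, a cyclotomic unit has the form $\prod_{a\ne0}(1-\mathbf e(a/p))^{n_a}$, with $n_a\in\mathbb Z$ and $\sum n_a=0$. Define an even integer-valued function on $\mathbb F_p$ by $\nu(a)=n_a+n_{-a}$ and $\nu(0)=0$. Put
$$\widehat\nu(k)=\frac1p\sum_a\nu(a)\mathbf e(ak/p).$$
Then $\widehat\nu(0)=0$ and $\sum_k\widehat\nu(k)=0$.

Suppose the logarithmic vectors $\ell$ are spiked, and put $b=-2\ell/p$. The Fourier series of $\log|1-\mathbf e(x)|$ gives
$$b(\sigma)=\sum_{n\ge1}\frac{\widehat\nu(n\sigma)}n.$$
So on $\mathbb F_p^\times$, the multiplicative Fourier coefficient of $b$ at $\chi\ne1$ is $L(1,\chi)$ times that of $\widehat\nu$. Both coefficients vanish at $\chi=1$. Also $|\sum_\sigma b(\sigma)\overline\chi(\sigma)|\le\sum|b|\ll1$. With norms taken for counting measure, Parseval's identity, Cauchy–Schwarz and (10) give
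$$\|b\|_2^2\ll\|\widehat\nu\|_2,\qquad\Big\|\widehat\nu-\sum_{n\le z}\frac{\mu(n)}n\,b(n\,\cdot)\Big\|_2^2\ll\frac1z+o(1).$$

We have $\|b\|_2\asymp1$ and $\sum_{\sigma\notin\mathcal E}b(\sigma)^2=o(1)$. Put $\mathcal E_z=\{\sigma/n:\sigma\in\mathcal E,\ 1\le n\le z\}\subset\mathbb F_p^\times$. It follows that
$$\|\widehat\nu\|_2\asymp1,\qquad\sum_{k\notin\mathcal E_z}|\widehat\nu(k)|^2\ll\frac1z+o(1).\tag{11}$$
In particular, for some fixed $z_0$ there is $k_0\in\mathcal E_{z_0}$ with $|\widehat\nu(k_0)|\gg1$.

Pass to a subsequence along which $\mathcal E=\{\sigma_1,\dots,\sigma_r\}$ has constant size. We may also assume that the cyclic groups generated by $(\sigma_j/p)_j$ converge, in the Hausdorff metric, to a closed subgroup of $(\mathbb R/\mathbb Z)^r$. This subgroup projects onto every coordinate circle. Hence its Lie algebra contains a vector $y$ with all $y_j\ne0$.

Fix a small $\eta>0$ and an integer $z\ge\max(z_0,\eta^{-2})$. Choose integers $s'$, depending on $p$, with $s'\sigma_j/p\to\eta y_j/z!$ modulo $1$ for every $j$. Put $s=z!\,s'$. For $k=\sigma_j/n\in\mathcal E_z$ we then have
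$$sk/p\longrightarrow\eta y_j/n\pmod1.$$

Let $\Delta(a)=\nu(a+s)-\nu(a)$, so that $|\widehat\Delta(k)|=|\mathbf e(sk/p)-1|\,|\widehat\nu(k)|$. Since $\Delta$ is integer-valued, $|\Delta|\le\Delta^2$. For large $p$, Parseval's identity and (11) now give
$$\eta\ll|\widehat\Delta(k_0)|\le\frac1p\sum_a|\Delta(a)|\le\frac1p\sum_a\Delta(a)^2\ll\eta^2+\frac1z+o(1)\ll\eta^2.$$
The implied constants do not depend on $\eta$. This is a contradiction when $\eta$ is small. ∎

**Proof of Theorem C.** Suppose that $u=P(\zeta)$ is a unit along a sequence of points of prime order $p$ with $\delta(\zeta)\to\infty$. Factor $P$ into the terms $P_i\circ\pi_i$ of §1. Each $\pi_i(\zeta)$ eventually has order $p$.

The logarithmic vectors $\ell$ of these units are spiked. First, (2) gives $\sum|\ell|\ll p$. Second, by Theorem A(1), the set $\mathcal E$ of those $\sigma$ for which some $\pi_i(\zeta)^\sigma$ is exceptional for $P_i$ has bounded size. Outside it, $|\ell|\ll p^{1-1/(3d)}$. Third, $\sum\ell=0$, so by Theorem A(2) the exceptional terms of the factors sum to $-(m(P)+o(1))p$. Since each $|P_i|$ is bounded on the compact torus, $\max|\ell|\gg p$.

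The same holds along every subsequence. By Proposition 7.1, $u$ is eventually not a cyclotomic unit.

Now suppose that $h_p^+\le p^A$ along a subsequence. The cyclotomic units have index $h_p^+$ in the unit group of $\mathbb Q(\mu_p)$ [Wa, Theorem 8.2]. Choose greedily a set $\mathcal T\subset\mathbb F_p^\times$ with $|\mathcal T|\ge(p-1)/|\mathcal E|^2$ such that the sets $t^{-1}\mathcal E$, for $t\in\mathcal T$, are disjoint. Let $u_t=P(\zeta^t)$, and fix an integer $k>A$.

For large $p$ we have $\binom{|\mathcal T|}k>h_p^+$. So two different $k$-element subsets of $\mathcal T$ give products $\prod u_t$ in the same class modulo cyclotomic units. Their quotient is a cyclotomic unit. Its logarithmic vector is a nonempty sum of at most $2k$ terms $\pm\ell(t\,\cdot)$, with distinct $t\in\mathcal T$.

The exceptional sets of these terms are disjoint, so the sum is again spiked. This contradicts Proposition 7.1. ∎

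## References

- **[Ax]** J. Ax, *On Schanuel's conjectures*, Ann. of Math. 93 (1971).
- **[BIR]** M. Baker, S. Ih, R. Rumely, *A finiteness property of torsion points*, Algebra Number Theory 2 (2008).
- **[BMZ]** E. Bombieri, D. Masser, U. Zannier, *Anomalous subvarieties: structure theorems and applications*, IMRN (2007).
- **[Bo]** D. Boyd, *Kronecker's theorem and Lehmer's problem for polynomials in several variables*, J. Number Theory 13 (1981).
- **[Ch]** Q. Cheng, *Small sums of roots of unity: polylogarithmic exceptional sets and conditional separation*, arXiv:2610.27231.
- **[CL]** A. Chambert-Loir, *Mesures et équidistribution sur les espaces de Berkovich*, J. reine angew. Math. 595 (2006).
- **[DH]** V. Dimitrov, P. Habegger, *Galois orbits of torsion points near atoral sets*, arXiv:1909.06051.
- **[DHS]** P. Destic, N. Hultberg, M. Szachniewicz, *Continuity of heights in families and complete intersections in toric varieties*, arXiv:2412.15988.
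- **[Di]** V. Dimitrov, *Convergence to the Mahler measure and the distribution of periodic points for algebraic Noetherian $\mathbb Z^d$-actions*, arXiv:1611.04664.
- **[FRL]** C. Favre, J. Rivera-Letelier, *Équidistribution quantitative des points de petite hauteur sur la droite projective*, Math. Ann. 335 (2006).
- **[GS1]** R. Gualdi, M. Sombra, *Limit heights and special values of the Riemann zeta function*, arXiv:2304.01966.
- **[GS2]** R. Gualdi, M. Sombra, *Heights of complete intersections in toric varieties*, arXiv:2412.16308.
- **[Ha]** P. Habegger, *Diophantine approximations on definable sets*, arXiv:1608.04547.
- **[La]** T. Y. Lam, *Serre's Problem on Projective Modules*, Springer, 2006.
- **[Li]** C. Lin, *Galois orbits of torsion points over polytopes near atoral sets*, preprint.
- **[LSV]** D. Lind, K. Schmidt, E. Verbitskiy, *Homoclinic points, atoral polynomials, and periodic points of algebraic $\mathbb Z^d$-actions*, arXiv:1108.4989.
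- **[Na]** F. Nazarov, *Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type*, St. Petersburg Math. J. 5 (1994).
- **[TV]** J. Tate, J. F. Voloch, *Linear forms in $p$-adic roots of unity*, IMRN (1996).
- **[Wa]** L. Washington, *Introduction to Cyclotomic Fields*, 2nd ed., Springer, 1997.
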